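\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]
\numberwithin{equation}{section}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathcal P}
\def\F{\mathcal F}
\def\1{\mathbf 1}
\def\vol{\operatorname{vol}}

\begin{document}
\title{Linear equations in syndetic sets of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Call a set of primes syndetic if, for some $m$, it contains at least
one of every $m$ consecutive primes. We prove that for any syndetic
sets $A_1,A_2,A_3$, every large odd integer lies in $A_1+A_2+A_3$
and almost every even integer lies in $A_1+A_2$. More generally,
every admissible linear system of finite complexity has the expected
order of magnitude of solutions in syndetic sets. No density
threshold and no local condition on the sets is needed.
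\end{abstract}
\maketitle

\section{Introduction}

Vinogradov \cite{V} proved that each large odd integer is a sum of
three primes, and his method also shows that almost all even
integers are sums of two. Green, Tao and Ziegler
\cite{GT,GTmob,GTZ} extended the three primes theorem to systems.
Let $\Psi=(\psi_1,\ldots,\psi_t)$ consist of non-constant
affine-linear forms $\Z^d\to\Z$. It has \emph{finite complexity} if
no two of the linear parts are proportional. It is \emph{admissible}
if no prime divides all values of $\psi_1\cdots\psi_t$. For such
systems, these authors count asymptotically the points of a large
convex body at which every $\psi_i$ is prime.

Li and Pan \cite{LP} studied how many primes may be discarded
without destroying Vinogradov's theorem. With Green's transference
principle \cite{G}, they showed that the three summands can be taken
from any sets whose lower densities in the primes add up to more
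than $2$. Shao \cite{S} found the sharp threshold $5/8$ for a single
set, and Shen \cite{Shen} extended this to three sets. For two
summands there is no threshold at all: Alsetri and Shao \cite{AS}
constructed sets $A$ of relative density arbitrarily near $1$ such
that $A+A$ misses a positive proportion of the even integers.

We shall show that all these obstructions disappear when the
discarded primes do not form long runs. Let
$\P=\{p_1<p_2<\cdots\}$ be the set of primes. A set $A\subseteq\P$
is \emph{$m$-syndetic} if it meets $\{p_j,\ldots,p_{j+m-1}\}$ for
every $j$, and \emph{syndetic} if this holds for some $m$. Its
relative density can be as small as $1/m$.

\begin{Thm}\label{t1}
Let $A_1,A_2,A_3\subseteq\P$ be syndetic. Then every sufficiently
large odd integer belongs to $A_1+A_2+A_3$, and all but $o(N)$ of
the even integers up to $N$ belong to $A_1+A_2$.
\end{Thm}

For example, every large odd integer equals $p_i+p_j+p_k$ with the
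indices $i,j,k$ in prescribed residue classes. The primes $p_{2j}$
are expected to be well distributed in progressions
\cite[Section 3]{M2}, but to our knowledge this is open even modulo
$3$.

Our main result treats all systems of finite complexity, and permits
a small proportion of long runs. Put
$$
D_m(A,N)=|\{j:\ p_{j+m-1}\le N,\ \ p_j,\ldots,p_{j+m-1}\notin A\}|.
$$

\begin{Thm}\label{t2}
Given positive integers $m,d,t,M$ and $\epsilon>0$, there is $c>0$
such that the following holds for all $N$ large in terms of these
parameters. Let $\Psi:\Z^d\to\Z^t$ be an admissible system of finite
complexity, with linear coefficients at most $M$ in absolute value.
Let $K\subseteq[-N,N]^d$ be convex, with $\vol K\ge\epsilon N^d$ and
$\Psi(K)\subseteq[1,N]^t$. If $A_1,\ldots,A_t\subseteq\P$ satisfy
$D_m(A_i,N)\le c\,\pi(N)$, in particular if they are $m$-syndetic,
then
$$
|\{x\in K\cap\Z^d:\ \psi_i(x)\in A_i\text{ for all }i\}|\ge
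\frac{cN^d}{(\log N)^t}.
$$
\end{Thm}

The case $m=1$ is a density version of the Green--Tao--Ziegler
theorem. The lower bound has the same order as the count for all
primes, although we do not optimize $c$. The class of systems cannot
be enlarged: if $\Psi$ is inadmissible or has infinite complexity,
then some $3$-syndetic sets contain no solution (Section 4).

Both theorems rest on a result about strings of consecutive primes.
An \emph{$s$-step nilsequence} is a function $x\mapsto\Theta(g^xy)$
on $\Z$. Here $G$ is a connected, simply connected, $s$-step
nilpotent Lie group with a lattice $\Gamma$, we have $g\in G$ and
$y\in G/\Gamma$, and $\Theta:G/\Gamma\to\R$ is Lipschitz. A family
of nilsequences is \emph{bounded} if it involves finitely many
manifolds $G/\Gamma$, and the functions $\Theta$ have uniformly
bounded suprema and Lipschitz constants. Write $[X]=\{1,\ldots,X\}$,
and let $\E$ denote an average. Throughout,
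$$
w=\log\log\log N,\qquad W=\prod_{p\le w}p,\qquad
X=\lfloor N/W\rfloor,
$$
and $\Z_W^*$ is identified with $\{b\in[W]:(b,W)=1\}$.

\begin{Thm}\label{t3}
For $m,s\ge1$ and $0<\beta\le1$ there is
$\gamma=\gamma(m,s,\beta)>0$ with the following property. Let $\F$
be a bounded family of $s$-step nilsequences with values in $[0,1]$,
and let $N$ be large in terms of $m,s,\beta,\F$. Suppose that
$F_b\in\F$ for $b\in\Z_W^*$, and that
$$
\E_{b\in\Z_W^*}\E_{x\in[X]}F_b(x)\ge\beta.
$$
Put $F(Wx+b)=F_b(x)$, and $F(n)=0$ if $(n,W)>1$. Then at least
$\gamma\,\pi(N)$ indices $j$ satisfy $p_{j+m-1}\le N$ and
$F(p_j)\cdots F(p_{j+m-1})>0$.
\end{Thm}

What matters is that $\gamma$ does not depend on $\F$. We use this
to show that the dense model of a syndetic set is bounded below
outside a small set, by a constant independent of the accuracy of
the model.

Strings of congruent primes were found by Shiu \cite{Shiu}, and
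Maynard \cite[Theorem 3.3]{M2} showed that they have positive
density. For clusters and strings in other special sets see
\cite{CPS,BHHMW,ST}. Our proof follows Maynard in averaging the
Maynard--Tao sieve \cite{M1} over tuples, a device going back to
\cite{GPY}. We weight each tuple by the product of the values of $F$
on it, and apply the Bombieri--Vinogradov theorem of Shao and
Ter\"av\"ainen \cite{ST}.

Dense models that are bounded below were used by Matom\"aki and Shao
\cite{MS} for three primes, and by Bienvenu, Shao and Ter\"av\"ainen
\cite{BST} for general systems. These papers, which treat almost
twin primes, are the closest to ours in method. They assume a
uniform lower bound for the density on Bohr sets or their higher
order analogues. An arbitrary syndetic set is not expected to
satisfy such a bound, and we work instead with all classes modulo
$W$ at once.

Theorem \ref{t3} is proved in Section 2. Theorems \ref{t1} and
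\ref{t2} are deduced in Section 3.

\section{Proof of Theorem \ref{t3}}

All $o(1)$ terms refer to $N\to\infty$. They are uniform in residue
classes, in shifts, and in the members of any given bounded family.
Bounded families remain bounded under translation, and under
applying a fixed Lipschitz function to boundedly many members. Also,
a function $n\mapsto\Phi((n-a)/W)$ on $a+W\Z$ extends to a
nilsequence with the same $\Theta$ as $\Phi$, since $g$ has a $W$-th
root.

Let $\Lambda'(n)=\1_\P(n)\log n$, and let $\omega(n)$ count the
distinct prime factors of $n$. For $u:[X]\to\R$, the Gowers norm is
defined by
$$
\|u\|_{U^{s+1}}^{2^{s+1}}=\E_{x,y}\prod_{e\in\{0,1\}^{s+1}}u(x+e\cdot y),
$$
the average being over those $(x,y)\in\Z\times\Z^{s+1}$ for which
all arguments lie in $[X]$. We quote two results.

\begin{Lem}\label{l1}
Let $\F$ be a bounded family of $s$-step nilsequences.

{\rm(i)} If $\E_{x\in[X]}|u(x)|=O(1)$ and $\|u\|_{U^{s+1}}=o(1)$,
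then $\E_{x\in[X]}u(x)\Phi(x)=o(1)$ for $\Phi\in\F$.

{\rm(ii)} For every $A\ge2$ there is $C\ge A$ such that, with
$z=(\log Y)^C$ and $P=\prod_{p\le z}p$,
$$
\sum_{q\le Y^{1/5}}\max_{(a,q)=1}\sup_{\Phi\in\F}
\bigg|\sum_{\substack{n\le Y\\ n\equiv a\ (q)}}
\Big(\Lambda'(n)-\frac{qP}{\phi(qP)}\1_{(n,P)=1}\Big)\Phi(n)\bigg|
\ll\frac{Y}{(\log Y)^A}.
$$
\end{Lem}

Part (i) is \cite[Corollary 11.6]{GT}. Part (ii) is
\cite[Theorem 1.3]{ST}, with the negligible prime powers removed.
The inequality $C\ge A$ is automatic in that theorem. Indeed, take
$q=1$ and $\Phi(n)=\cos(2\pi n/p)$ with a prime $p\in(z,2z]$. The
inner sum then has size $\asymp Y/p$, by the Siegel--Walfisz theorem
and the fundamental lemma of the sieve.

Set
$$
\theta=2^{-s-4},\qquad R=N^\theta,\qquad B=\frac{\phi(W)}W\log R.
$$
For real $f\in C_c^\infty(\R^r)$ define
$$
\lambda_f(n_1,\ldots,n_r)=\sum_{d_1\mid n_1,\ldots,d_r\mid n_r}
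\mu(d_1)\cdots\mu(d_r)\,
f\Big(\frac{\log d_1}{\log R},\ldots,\frac{\log d_r}{\log R}\Big)
$$
and $I(f)=\int_{[0,\infty)^r}(\partial_1\cdots\partial_rf)^2$. We
say that $f$ has \emph{level} $l$ if it vanishes at the points of
$[0,\infty)^r$ whose coordinates have sum greater than $l$. For a
parameter $z$ with $\log N\le z\le(\log N)^{O(1)}$, put
$$
\rho(n)=\prod_{w<p\le z}\frac p{p-1}\1_{p\nmid n}.
$$
The next estimate is proved by the Fourier method of
\cite[Appendix D]{GT} and \cite{Poly}.

\begin{Lem}\label{l2}
Fix $D,r\ge1$, integers $v\ge u\ge1$, a surjection
$\kappa:[r]\to[u]$, and $f\in C_c^\infty(\R^r)$ of level $2^{s+2}$.
Let $L_j=W\ell_j+c_j$, $j\in[v]$, be distinct forms on $\Z^D$, where
$(c_j,W)=1$ and each $\ell_j$ is a non-zero linear form with
coefficients in $\{0,1\}$. Call a prime $p>w$ exceptional if
$p\mid c_i-c_j$ for some $i\ne j$ with $\ell_i=\ell_j$, and let
$\sigma$ be the sum of the reciprocals of the exceptional primes.
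For convex $K\subseteq[-X,X]^D$, put
$$
S=\sum_{x\in K\cap\Z^D}
\lambda_f(L_{\kappa(1)}(x),\ldots,L_{\kappa(r)}(x))
\prod_{u<j\le v}\rho(L_j(x)).
$$
Then $S\ll e^{O(\sigma)}B^{-u}X^D$. Suppose moreover that
$\sigma\le w^{-1/2}$, $r=2u$, $f=g\otimes g$ and
$\kappa(j)=\kappa(u+j)=j$, so that the first factor is
$\lambda_g(L_1,\ldots,L_u)^2$. Then
$$
S=B^{-u}\big(I(g)\vol K+o(X^D)\big).
$$
\end{Lem}

\begin{proof}
Let $Q=\prod_{j>u}L_j(x)$, $P'=\prod_{w<p\le z}p$ and
$J=\lceil(\log\log N)^2\rceil$. Expand $\lambda_f$, and use
Bonferroni's inequality in the form
$$
\1_{(Q,P')=1}=\sum_{\substack{d_0\mid(Q,P')\\ \omega(d_0)<J}}\mu(d_0)
+O\bigg(\sum_{\substack{d_0\mid(Q,P')\\ \omega(d_0)=J}}1\bigg).
$$
Only squarefree $d_0,\ldots,d_r$ coprime to $W$ occur, and their
product is at most $z^JN^{1/4}=N^{1/4+o(1)}$. The divisibility
conditions on $x$ are periodic modulo $q=[d_0,\ldots,d_r]$, with a
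density $\delta(d_0,\ldots,d_r)\le\prod_{p\mid q}(v/p)$. They hold
at $\delta\vol K+O(qX^{D-1})$ points of $K$, and these errors total
$O(N^{1/2+o(1)}X^{D-1})$. The sum of $\delta$ over the tuples with
$\omega(d_0)\ge J$ and $d_1,\ldots,d_r\le N$ is at most
$$
2^{-J}\prod_{p\le N}(1+O(1/p)),
$$
which decays faster than any power of $\log N$. We may therefore
discard the Bonferroni error and extend the main term to all
$d_0\mid P'$.

Fourier inversion gives
$f(t)=\int_{\R^r}\widehat f(\xi)e^{-\sum\tau_it_i}\,d\xi$, where
$\tau_i=1+\sqrt{-1}\,\xi_i$ and $\widehat f$ decays rapidly. By the
Chinese remainder theorem,
$$
S=\vol K\int\widehat f(\xi)\prod_{p>w}E_p(\xi)\,d\xi+o(B^{-u}X^D),
$$
where
$$
E_p=\E_{x\bmod p}\prod_{j\le u}(1-y_j\1_{p\mid L_j(x)})
\prod_{j>u}\frac p{p-1}\1_{p\nmid L_j(x)},\qquad
y_j=1-\prod_{\kappa(i)=j}(1-p^{-\tau_i/\log R}),
$$
and the product over $j>u$ is omitted when $p>z$. Since
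$y_j\ll p^{-1/\log R}$, we have $\prod|E_p|\le(\log N)^{O(1)}$. So
we may restrict to $|\xi|\le(\log R)^{1/2}$.

Each event $p\mid L_j(x)$ has probability $1/p$. Two such events
have joint probability at most $p^{-2}$ unless $p$ is exceptional,
because distinct non-zero $0$--$1$ vectors are linearly independent
modulo $p$. Thus $E_p=1-\sum_jy_j/p$, with an error $O(1/p)$ for
exceptional $p$ and $O(p^{-2})$ otherwise. Writing
$\tau_V=\sum_{i\in V}\tau_i$, we get
$$
\prod_{p>w}E_p=e^{O(\sigma)+o(1)}\prod_{j\le u}\
\prod_{\emptyset\ne V\subseteq\kappa^{-1}(j)}\ \prod_{p>w}
(1-p^{-1-\tau_V/\log R})^{(-1)^{|V|+1}}.
$$
The pole of the zeta function gives
$\prod_{p>w}(1-p^{-1-\tau_V/\log R})=(1+o(1))\tau_V/B$. For each $j$
the exponents $(-1)^{|V|+1}$ add up to $1$. Hence
$$
\prod_{p>w}E_p=e^{O(\sigma)+o(1)}B^{-u}\prod_{j\le u}\prod_V
\tau_V^{(-1)^{|V|+1}}.
$$
The last product grows at most polynomially in $\xi$, as
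$|\tau_V|\ge1$. This proves the upper bound. In the special case,
its $j$-th factor is
$$
\frac{\tau_j\tau_{u+j}}{\tau_j+\tau_{u+j}}
=\int_0^\infty\tau_j\tau_{u+j}e^{-(\tau_j+\tau_{u+j})t_j}\,dt_j,
$$
so that its integral against $\widehat f$ over $\R^r$ equals $I(g)$.
\end{proof}

We now choose the sieve. Maynard \cite[Proposition 4.3]{M1} showed
that, for large $k$, the supremum of
$$
\sum_{j=1}^k\int\Big(\int\widetilde g\,dt_j\Big)^2\prod_{i\ne j}dt_i
\bigg/\int\widetilde g^{\,2}
$$
over functions $\widetilde g$ supported on the simplex
$\{t_i\ge0,\ \sum t_i\le1\}$ exceeds $\log k-2\log\log k-2$. By
continuity in $L^2$, we may take $\widetilde g$ smooth and supported
in the interior. On $[0,\infty)^k$ put
$g(t)=\int_{t_1}^\infty\cdots\int_{t_k}^\infty\widetilde g$, and
extend $g$ to a member of $C_c^\infty(\R^k)$. Let $g_j$ be the
function of $k-1$ variables obtained by setting $t_j=0$. In this way
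we fix $k\ge2$ and $g$ of level $1$, depending only on $m$ and $s$,
with
\begin{equation}\label{e1}
I(g)=1,\qquad \theta\sum_{j=1}^kI(g_j)\ge m.
\end{equation}

Let $0<\eta\le1$ be a constant to be chosen, and put
$H=W\lfloor\eta\log R/W\rfloor$. For $b\in[W]$, the set
$U_b=\{h\in[H]:(b+h,W)=1\}$ has cardinality
$$
H'=H\phi(W)/W=(\eta+o(1))B.
$$
For a tuple $h$ of distinct integers, let $\sigma(h)$ be the sum of
$1/p$ over the primes $p>w$ dividing $\prod_{i<j}(h_i-h_j)$. We
claim that for fixed $r$ and $C$,
\begin{equation}\label{e2}
\sum_{\substack{h\in U_b^r\\ \text{distinct entries}}}
(e^{C\sigma(h)}-1)\ll\frac{H'^r}w.
\end{equation}
Indeed, for some $C'=C'(r,C)$ the summand is at most
$$
\sum_{i<j}\ \sum_{\substack{1<q\le H,\ (q,W)=1\\ q\mid h_i-h_j}}
\frac{\mu^2(q)C'^{\omega(q)}}q.
$$
Given $h_i$ and $q$, the proportion of $h_j\in U_b$ with
$q\mid h_i-h_j$ is at most $1/q+W/H$. The average is therefore
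$\ll1/w+(W/H)(\log H)^{O(1)}\ll1/w$, as claimed.

Let $\mathcal H_b$ be the set of $h\in U_b^k$ with distinct entries
and $\sigma(h)\le w^{-1/2}$. By \eqref{e2},
$|\mathcal H_b|=(1-o(1))H'^k$. Define
$$
\nu_h(n)=\lambda_g(n+h_1,\ldots,n+h_k)^2.
$$

\begin{Lem}\label{l3}
Let $b\in[W]$, $h\in\mathcal H_b$ and $j\in[k]$, and let $\Phi$
belong to a bounded family of $s$-step nilsequences. With $n=Wx+b$
and $x$ ranging over $[X]$,
\begin{align}
\E_x\nu_h(n)\Phi(x)&=B^{-k}\big(\E_x\Phi(x)+o(1)\big),\label{e3}\\
\E_x\Lambda'(n+h_j)\nu_h(n)\Phi(x)
&=B^{-k}(\log R)\big(I(g_j)\E_x\Phi(x)+o(1)\big).\label{e4}
\end{align}
\end{Lem}

\begin{proof}
Put $\Xi(x)=B^k\nu_h(Wx+b)\ge0$. For non-empty
$V\subseteq\{0,1\}^{s+1}$, apply Lemma \ref{l2} to the forms
$W(x+e\cdot y)+b+h_i$, where $e\in V$ and $i\in[k]$, on the polytope
defining the Gowers norm. The function $g^{\otimes2|V|}$ has level
$2^{s+2}$, and $\sigma=\sigma(h)$. We obtain
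$$
\E_{x,y}\prod_{e\in V}\Xi(x+e\cdot y)=1+o(1).
$$
Expanding the norm gives $\|\Xi-1\|_{U^{s+1}}=o(1)$. Also
$\E_x\Xi(x)\ll1$ by Lemma \ref{l2}, so \eqref{e3} follows from
Lemma \ref{l1}(i).

Let $\nu^*(n)=\lambda_{g_j}((n+h_i)_{i\ne j})^2$. The same argument,
applied to $B^{k-1}\rho(n+h_j)\nu^*(n)$, gives
\begin{equation}\label{e5}
\E_x\rho(n+h_j)\nu^*(n)\Phi(x)=B^{1-k}\big(I(g_j)\E_x\Phi(x)+o(1)\big).
\end{equation}
If $n+h_j$ is a prime greater than $R$, then $\nu_h(n)=\nu^*(n)$.
The integers $n\le R$ are negligible by the divisor bound. Since
$BW/\phi(W)=\log R$, it remains to prove, for a suitable $z$, that
\begin{equation}\label{e6}
\sum_{x\in[X]}\Big(\Lambda'-\frac W{\phi(W)}\rho\Big)(n+h_j)\,
\nu^*(n)\Phi(x)\ll\frac N{(\log N)^{k+1}}.
\end{equation}

Regard $\Phi(x)$ as a nilsequence in $n'=n+h_j$. Take $z$ and $P$
from Lemma \ref{l1}(ii), with $Y=WX+b+h_j$ and with $A$ large in
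terms of $k$. Expand $\nu^*$. Each term has a bounded coefficient
and restricts $n'$ to at most one class modulo a multiple
$q\le WR^2$ of $W$. Each $q$ arises from $O(1)^{\omega(q)}$ terms.

If the class is not reduced, its elements are divisible by a prime
$p>w$ dividing some $h_i-h_j$ with $i\ne j$. As $p\le H\le z$, both
$\rho(n')$ and $\Lambda'(n')$ then vanish for $n'>H$. On a reduced
class,
$$
\frac{qP}{\phi(qP)}\1_{(n',P)=1}
=\Big(1+O\Big(\frac{\log N}z\Big)\Big)\frac W{\phi(W)}\rho(n').
$$
Let $E(q)$ be the largest absolute contribution to \eqref{e6} of a
term with modulus $q$. Lemma \ref{l1}(ii) now gives
$\sum_qE(q)\ll N(\log N)^{3-A}$, while trivially
$E(q)\ll N(\log N)/q$. By the Cauchy--Schwarz inequality,
$$
\sum_qO(1)^{\omega(q)}E(q)\ll N(\log N)^{O_k(1)-A/2}.
$$
This proves \eqref{e6}, which together with \eqref{e5} gives
\eqref{e4}.
\end{proof}

We can now prove Theorem \ref{t3}. Below, $\E_n$ is the average over
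$n=Wx+b$ with $x\in[X]$ and $b\in[W]$, and $\sum_h$ runs over the
corresponding set $\mathcal H_b$. Put
$$
\Phi_h(n)=\prod_{i=1}^kF(n+h_i),\qquad T=B^{-k}\E_n\sum_h\Phi_h(n).
$$
The functions $x\mapsto\Phi_h(Wx+b)$ form a bounded family. Clearly
$T\ll1$. Since $F$ vanishes off the integers coprime to $W$,
Jensen's inequality gives
\begin{equation}\label{e7}
T=B^{-k}\E_n\Big(\sum_{h_0\in[H]}F(n+h_0)\Big)^k+o(1)
\ge(\beta\eta)^k-o(1).
\end{equation}
The main term here is independent of $\F$. By Lemma \ref{l3},
\eqref{e1} and $\1_\P\ge\Lambda'/\log(2N)$,
\begin{align*}
S_0&:=\E_n\sum_h\nu_h(n)\Phi_h(n)=T+o(1),\\
S_1&:=\E_n\sum_h\nu_h(n)\Phi_h(n)\sum_{j=1}^k\1_\P(n+h_j)\ge mT-o(1).
\end{align*}

We also need two upper bounds. Fix $\chi\in C_c^\infty(\R)$ of level
$1$ with $\chi(0)=1$. If $h_0\in[H]$ and $n+h_0>R$ is prime, then
$h_0\in U_b$ and $\lambda_\chi(n+h_0)^2=1$. So Lemma \ref{l2} and
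\eqref{e2} give
$$
S_2:=\E_n\sum_h\nu_h(n)
\sum_{h_0\in[H]\setminus\{h_1,\ldots,h_k\}}\1_\P(n+h_0)
\le C_1\eta^{k+1}+o(1).
$$
Next, suppose that $h$ and $h'$ have $r$ distinct entries between
them. Then $\nu_h\nu_{h'}$ is covered by Lemma \ref{l2}, with
$f=g^{\otimes4}$ and $r$ forms. Each set of $r$ entries comes from
$O(1)$ pairs $h,h'$. By \eqref{e2} again,
$$
S_3:=\E_n\Big(\sum_h\nu_h(n)\Big)^2\ll\sum_{r=k}^{2k}(H'/B)^r,
$$
so $S_3\le C_2$. The constants $C_1,C_2\ge1$ depend only on $m$ and
$s$. Choose $\eta=\beta^k/(2kC_1)$.

Let $\mathcal G$ be the set of $n$ in our range such that $(n,n+H]$
contains at least $m$ primes, and $F$ is positive at every prime in
this interval. The expression
$$
\Phi_h(n)\bigg(\sum_{j=1}^k\1_\P(n+h_j)-(m-1)
-k\sum_{h_0\in[H]\setminus\{h_1,\ldots,h_k\}}\1_\P(n+h_0)\bigg)
$$
is at most $k$, and is positive only if $n\in\mathcal G$. Hence, by
\eqref{e7},
$$
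k\,\E_n\1_{\mathcal G}(n)\sum_h\nu_h(n)\ge S_1-(m-1)S_0-kS_2
\ge\tfrac12(\beta\eta)^k-o(1).
$$
The Cauchy--Schwarz inequality and the bound for $S_3$ show that
$$
|\mathcal G|\ge\frac{(\beta\eta)^{2k}}{5k^2C_2}N
$$
for large $N$. Discard the $O(H)$ elements with $n+H>N$, and send
each remaining $n$ to the index $j$ of the first prime after $n$.
This index has the required properties, and it arises at most
$H\le\log N$ times. So we may take
$\gamma=(\beta\eta)^{2k}/(6k^2C_2)$. \qed

\section{Proofs of Theorems \ref{t1} and \ref{t2}}

For $b\in\Z_W^*$, let $\Lambda_b(x)=\frac{\phi(W)}W\Lambda'(Wx+b)$.
We use the following results of Green and Tao, which are
unconditional by \cite{GTmob,GTZ}.

\begin{Lem}\label{l4}
{\rm(i)} For $\Phi$ in a bounded family of nilsequences,
$$
\E_{x\in[X]}(\Lambda_b(x)-1)\Phi(x)=o(1).
$$

{\rm(ii)} For $s\ge1$ and $\delta>0$, there are $\tau>0$ and a
bounded family $\F_0=-\F_0$ of $s$-step nilsequences with values in
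$[-1,1]$ such that the following holds for large $N$. If
$|u|\le1+\Lambda_b$ and $\|u\|_{U^{s+1}}>\delta$, then
$\E_{x\in[X]}u(x)\Phi(x)>2\tau$ for some $\Phi\in\F_0$.

{\rm(iii)} For $d,t,M\ge1$ and $\kappa>0$, there is $\delta>0$ such
that the following holds for large $N$. Let $\Psi:\Z^d\to\Z^t$ have
finite complexity and linear coefficients bounded by $M$. Let
$K\subseteq[-X,X]^d$ be convex with $\Psi(K)\subseteq[1,X]^t$. If
$|u_i|\le1+\Lambda_{b_i}$ for some $b_i\in\Z_W^*$, and
$\min_i\|u_i\|_{U^{t+1}}\le\delta$, then
$$
\bigg|\sum_{y\in K\cap\Z^d}\prod_{i=1}^tu_i(\psi_i(y))\bigg|\le\kappa X^d.
$$
\end{Lem}

These are Propositions 10.2, 10.1 and 7.1 of \cite{GT},
respectively. The last two are used with the majorant of
Proposition 6.4 there, and (iii) includes the reduction to normal
form in Section 4 of that paper. The exact choice of the slowly
growing function $w$ plays no role in them.

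We first construct the dense model. The iteration is a boosting
argument of the kind used in \cite{TTV}.

\begin{Lem}\label{l5}
For $m,s\ge1$ and $0<\beta\le1$ there is $c_0=c_0(m,s,\beta)>0$ with
the following property. Let $\delta>0$, and let $N$ be large in
terms of $m,s,\beta,\delta$. Suppose that $A\subseteq\P$ and
$D_m(A,N)\le c_0\pi(N)$, and put $f_b(x)=\Lambda_b(x)\1_A(Wx+b)$.
Then there are functions $g_b:[X]\to[0,1]$ such that
$\|f_b-g_b\|_{U^{s+1}}\le\delta$ for every $b\in\Z_W^*$, and
\begin{equation}\label{e8}
\E_{b\in\Z_W^*}\E_{x\in[X]}\1_{g_b(x)<c_0}\le\beta.
\end{equation}
\end{Lem}

\begin{proof}
Take $\gamma$ from Theorem \ref{t3}, and put $c_0=\gamma/(10m)$. For
$i=1,2$, let $\chi_i:[0,1]\to[0,1]$ equal $1$ up to $ic_0$, equal
$0$ from $(i+1)c_0$ on, and be linear in between. Take $\tau$ and
$\F_0$ from Lemma \ref{l4}(ii). We may assume that $\tau\le c_0$
and, by Lemma \ref{l4}(i), that $\E\Lambda_b\le4/3$.

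Fix $b$, and write $a(x)=\1_A(Wx+b)$. Start with $g=0$. As long as
some $\Phi\in\F_0\cup\{\chi_2\circ g\}$ satisfies
$$
\E\,\Lambda_b(a-g)\Phi>\tau,
$$
replace $g$ by $\max\{0,\min\{1,g+\tau\Phi/2\}\}$. Truncation to
$[0,1]$ does not increase the distance to $a$. So each step
decreases $\E\Lambda_b(a-g)^2$ by at least
$\tau^2-\frac14\tau^2\E\Lambda_b\ge\frac23\tau^2$, and the process
stops within $2/\tau^2$ steps. The final function $g_b$ lies in a
bounded family of $s$-step nilsequences which is independent of $N$,
$b$ and $A$.

For $\Phi\in\F_0$, Lemma \ref{l4}(i) gives
$$
\E(f_b-g_b)\Phi=\E\,\Lambda_b(a-g_b)\Phi+\E(\Lambda_b-1)g_b\Phi
\le\tau+o(1).
$$
Thus $\|f_b-g_b\|_{U^{s+1}}\le\delta$. The stopping rule also gives
\begin{equation}\label{e9}
\E f_b\,\chi_2(g_b)\le\E\,\Lambda_b\,g_b\,\chi_2(g_b)+\tau\le5c_0.
\end{equation}

Suppose that \eqref{e8} fails. Then Theorem \ref{t3} applies to
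$F_b=\chi_1\circ g_b$. At most $c_0\pi(N)$ of the resulting strings
miss $A$, and each prime lies in at most $m$ strings. So at least
$(\gamma-c_0)\pi(N)/m\ge9c_0\pi(N)$ primes $p\le N$ in $A$ have
$F(p)>0$. For each such $p=Wx+b$ we have $\chi_2(g_b(x))=1$. Hence
$$
(9c_0-o(1))N\le\frac W{\phi(W)}\sum_{b\in\Z_W^*}\sum_{x\in[X]}
f_b(x)\chi_2(g_b(x))\le5c_0N
$$
by \eqref{e9}, which is impossible.
\end{proof}

The exceptional set in \eqref{e8} may contain whole classes modulo
$W$. The next lemma shows that the local solutions of $\Psi$ cannot
concentrate on them. It takes the place of the addition theorem for
$\Z_q^*$ in \cite{LP}.

\begin{Lem}\label{l6}
Let $\Psi$ be as in Theorem \ref{t2}, and let $\Omega$ be the set of
$a\in[W]^d$ such that every $\psi_i(a)$ is coprime to $W$. There is
$C_3=C_3(d,t,M)$ such that $|\Omega|\ge C_3^{-1}W^d(\phi(W)/W)^t$,
and
$$
\E_{a\in\Omega}\,e(\psi_i(a)\bmod W)\le
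C_3\big(\E_{b\in\Z_W^*}e(b)\big)^{1/2}
$$
for every $i\in[t]$ and every $e:\Z_W^*\to[0,1]$.
\end{Lem}

\begin{proof}
The set $\Omega$ is the product of the analogous sets $\Omega_p$ for
$p\le w$, and these are non-empty by admissibility. If $p>2M^2+2t$,
the linear parts of the forms are non-zero and pairwise independent
modulo $p$. Then
$$
p^{-d}|\Omega_p|\ge1-t/p=(1-1/p)^t(1+O(p^{-2})).
$$
The remaining primes are bounded, so the first assertion follows.

Let $r_p$ be the density of the distribution of $\psi_i(a)$, for
$a\in\Omega_p$, relative to the uniform measure on $\Z_p^*$. Always
$r_p\le p$. For $p>2M^2+2t$, each fibre has between
$p^{d-1}(1-(t-1)/p)$ and $p^{d-1}$ points, so $r_p=1+O(1/p)$. Since
$r_p$ has mean $1$, we get $\E r_p^2=1+O(p^{-2})$. Thus the density
$\prod_{p\le w}r_p$ on $\Z_W^*$ has bounded mean square. The second
assertion follows from the Cauchy--Schwarz inequality and
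$e^2\le e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Choose $\beta\in(0,1]$ with $3^dtC_3\beta^{1/2}\le\epsilon/4$, and
let $c_0=c_0(m,t,\beta)$. Then take $\delta$ from Lemma
\ref{l4}(iii) with $\kappa=c_0^t\epsilon/(4t)$. This order of
choices is possible because $c_0$ does not depend on $\delta$.
Assume that $D_m(A_i,N)\le c_0\pi(N)$ for all $i$. Let $f_{i,b}$ and
$g_{i,b}$ be given by Lemma \ref{l5} with $s=t$, and put
$e_i(b)=\E_x\1_{g_{i,b}(x)<c_0}$.

For $a\in\Omega$, write $\psi_i(Wy+a)=W\psi_{i,a}(y)+b_i$, where
$b_i=b_i(a)\in\Z_W^*$. The form $\psi_{i,a}$ has the same linear
part as $\psi_i$. Let $K_a$ be the set of lattice points of the
convex set
$$
\{y\in[-X,X]^d:\ Wy+a\in K,\ \ 1\le\psi_{i,a}(y)\le X\text{ for all }i\}.
$$
This set is obtained from $(K-a)/W$ by removing boundedly many slabs
of bounded width, so $|K_a|\ge\epsilon X^d-O(X^{d-1})$. Each
$\psi_{i,a}$ takes any given value at most $3^dX^{d-1}$ times on
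$K_a$. Therefore
$$
\sum_{y\in K_a}\prod_{i=1}^tg_{i,b_i}(\psi_{i,a}(y))
\ge c_0^tX^d\Big(\epsilon-o(1)-3^d\sum_{i=1}^te_i(b_i)\Big).
$$
By Lemma \ref{l6} and \eqref{e8}, the right side has average at
least $c_0^t\epsilon X^d/2$ over $a\in\Omega$. Replacing the
functions $g_{i,b_i}$ by $f_{i,b_i}$ one at a time costs at most
$t\kappa X^d$, by Lemma \ref{l4}(iii). Hence
$$
\sum_{a\in\Omega}\sum_{y\in K_a}\prod_{i=1}^tf_{i,b_i}(\psi_{i,a}(y))
\ge\frac{c_0^t\epsilon}4X^d|\Omega|
\ge\frac{c_0^t\epsilon}{5C_3}N^d\Big(\frac{\phi(W)}W\Big)^t.
$$
Each non-zero term is at most $(\phi(W)\log N/W)^t$, and comes from
a different point $x=Wy+a\in K$ with $\psi_i(x)\in A_i$ for all $i$.
The theorem follows with $c=\min\{c_0,c_0^t\epsilon/(5C_3)\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Choose $m$ such that all three sets are $m$-syndetic. For odd $n$,
the system $(x,y,n-x-y)$ has finite complexity. It is admissible,
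since modulo any prime one of the points $(1,1)$ and $(1,2)$ makes
all three forms non-zero. Theorem \ref{t2}, with $N=n$ and
$K=\{x,y\ge1,\ x+y\le n-1\}$, gives $\gg_mn^2/(\log n)^3$
representations of $n$.

For the binary statement, fix $0<\epsilon<1$. Apply Lemma \ref{l5}
to $A_1$ and $A_2$ with $s=1$, $\beta=\epsilon^2$ and
$\delta=c_0^2\epsilon^2/10$. At $n=Wx+b$, where $x\in[X]$ and
$b\in\Z_W^*$, define
\begin{gather*}
u(n)=\frac W{\phi(W)},\qquad v_i(n)=u(n)\1_{g_{i,b}(x)<c_0},\\
f_i(n)=u(n)f_{i,b}(x),\qquad g_i(n)=u(n)g_{i,b}(x),
\end{gather*}
and let these functions vanish elsewhere. With $*$ denoting
convolution on $\Z$,
$$
g_1*g_2\ge c_0^2\,(u*u-v_1*u-u*v_2).
$$
For even $n\in[\epsilon N,N]$, the Chinese remainder theorem gives
$$
u*u(n)\ge2(n-O(W))\prod_{p>2}\Big(1-\frac1{(p-1)^2}\Big)\ge\epsilon N.
$$
By \eqref{e8}, the sum of $v_1*u+u*v_2$ over $\Z$ is at most
$2\epsilon^2N^2$. So $g_1*g_2(n)\ge c_0^2\epsilon N/2$ for all but
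$4\epsilon N$ of these $n$.

For real functions $\alpha,\alpha'$ on $[X]$, the Cauchy--Schwarz
inequality and Parseval's identity give
$$
\|\alpha*\alpha'\|_{\ell^1}\le(2X)^{1/2}\|\widehat\alpha\|_4
\|\widehat{\alpha'}\|_4\le\sqrt2\,X^2\|\alpha\|_{U^2}\|\alpha'\|_{U^2}.
$$
We have $\|g_{i,b}\|_{U^2}\le1$ and $\|f_{i,b}\|_{U^2}\le2$. Summing
over all pairs of classes, we obtain
$\|f_1*f_2-g_1*g_2\|_{\ell^1}\le5\delta N^2$. The two convolutions
thus differ by $c_0^2\epsilon N/2$ or more at no more than
$\epsilon N$ points. It follows that $f_1*f_2(n)>0$, and hence
$n\in A_1+A_2$, for all but $6\epsilon N$ even $n\le N$.
\end{proof}

\section{Further Remarks}

Theorem \ref{t2} leads to a classification of the linear systems
that syndetic sets cannot avoid.

\begin{Cor}
Let $\Psi=(\psi_1,\ldots,\psi_t)$ be a system whose linear parts are
all positive at some point of $\R^d$. The following are equivalent.

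{\rm(i)} $\Psi$ is admissible and has finite complexity.

{\rm(ii)} For all syndetic $A_1,\ldots,A_t\subseteq\P$, there is
$x\in\Z^d$ with $\psi_i(x)\in A_i$ for every $i$.
\end{Cor}

\begin{proof}
Assume (i). Choose a closed ball in $[-1,1]^d$ on which all the
linear parts take values in $(0,1)$, and apply Theorem \ref{t2} to
its dilate by $N$.

If a prime $p$ divides all values of $\psi_1\cdots\psi_t$, then (ii)
fails for $A_i=\P\setminus\{p\}$. Suppose finally that
$\psi_2=\alpha\psi_1+\alpha'$ with $\alpha\ne0$. Take two copies of
$\P$. Join $p_{2j-1}$ to $p_{2j}$ within each copy, and join $p$ in
the first copy to $\alpha p+\alpha'$ in the second whenever the
latter is prime. This graph is a union of two matchings, so it is
bipartite. Let $A_1$ and $A_2$ be the parts of one colour class
lying in the two copies. Each contains one of $p_{2j-1},p_{2j}$ for
every $j$, and is therefore $3$-syndetic. But no $x$ has both
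$\psi_1(x)\in A_1$ and $\psi_2(x)\in A_2$.
\end{proof}

Li and Pan \cite[Section 4]{LP} found sets of relative density $1$
whose sumset omits infinitely many even integers. The same can
happen for syndetic sets, so the exceptional set in Theorem \ref{t1}
need not be finite. Let $n_1=8$ and $n_{k+1}=n_k!$. If $p+p'=n_k$
with $p,p'$ prime and $k\ge2$, then $p\ne p'$. So neither prime
divides $n_k$, and both lie in $(n_{k-1},n_k)$. These pairs
therefore form a matching on $\P$. Add the pairs
$\{p_{2j-1},p_{2j}\}$, and let $A$ be a colour class of the
resulting bipartite graph. Then $A$ is $3$-syndetic, and
$n_k\notin A+A$ for all $k\ge2$.

Finally, the point from which the ternary statement holds depends
only on $m$. Hence there is a function $m(n)\to\infty$ such that a
large odd $n$ lies in $A_1+A_2+A_3$ whenever each $A_i$ meets every
string of $m(n)$ consecutive primes up to $n$. This covers some sets
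of relative density zero. We have not obtained an explicit rate of
growth for $m(n)$.

\end{document}
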